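\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\CC{\mathbb{C}}
\def\T{\mathcal{T}}
\def\G{\mathcal{G}}
\def\Ham{\operatorname{Ham}}
\def\Aut{\operatorname{Aut}}
\def\osc{\operatorname{osc}}
\def\dist{\operatorname{dist}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\htop{h_{\mathrm{top}}}
\def\eps{\varepsilon}

\begin{document}

\title{Hofer's metric and topological entropy on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Main result}\label{S:result}

Let $S^2$ be the round sphere, with its area form $\omega$ scaled to have total area $1$. The group $\Ham(S^2)$ consists of all $C^\infty$ diffeomorphisms preserving $\omega$. It carries Hofer's norm
\[
 \|\phi\|=\inf\int_0^1\osc H_t\,dt,\qquad \osc=\max-\min,
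\]
where $H$ runs over the Hamiltonians generating $\phi$, and the bi-invariant metric $d(\phi,\psi)=\|\phi^{-1}\psi\|$. Write $\Aut$ for the set of time-one maps of autonomous Hamiltonians. Write $\T\subset\Aut$ for the abelian group generated by the smooth functions of the height $x_3$.

In his paper on diameters of the disk, Khanevsky \cite{Kh1} stated two facts about equators of $S^2$. Their Hofer distance is at most logarithmic in the number of intersection points, and an autonomous flow cannot carry an equator arbitrarily far. Buhovsky, Feuerstein, Polterovich and Shelukhin \cite{BFPS} proved that every autonomous map is conjugate to one within a universal distance of $\T$. For such maps $\T$ thus plays the role of a maximal torus. Recently Polterovich and Shelukhin \cite{PS2} proved that the space of equators is unbounded, and deduced that this picture fails for general maps: there are $f\in\Ham(S^2)$ and $c>0$ with
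\begin{equation}\label{E:PS}
 d(f^n,\Aut)\ge cn\qquad\text{for all }n\ge1 .
\end{equation}

We show that topological entropy is the only source of this failure, and we bound its effect.

\begin{thm}\label{T:entropy}
There is a constant $C$ such that for every $\phi\in\Ham(S^2)$ one can find $\tau\in\T$ and $g\in\Ham(S^2)$ with
\[
 d(\phi,g\tau g^{-1})\le C\,(1+\htop(\phi)).
\]
In particular, $d(\phi,\Aut)\le C\,(1+\htop(\phi))$.
\end{thm}

Without conjugation we get an analogue, for diffeomorphisms, of Khanevsky's logarithmic bound.

\begin{thm}\label{T:log}
There is a constant $C$ such that for every $\phi\in\Ham(S^2)$
\[
 d(\phi,\T)\le C\,(1+\log\|D\phi\|_\infty).
\]
\end{thm}

Both estimates have the optimal order of growth. This follows from \eqref{E:PS}, since $\htop(f^n)$ and $\log\|Df^n\|_\infty$ are $O(n)$. Theorem~\ref{T:entropy} is false on surfaces of large genus (see Section~\ref{S:general}).

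\begin{cor}\label{C:main}
There is a constant $C$ such that the following holds for all $\phi\in\Ham(S^2)$.
\begin{enumerate}
\item Let $\underline h(\phi)=\inf_\psi\,(\htop(\psi)+d(\phi,\psi))$ be the largest $1$-Lipschitz function below the entropy. Then
\[
 \underline h(\phi)\le d(\phi,\Aut)\le C\,(1+\underline h(\phi)).
\]
\item Some equator is moved by $\phi$ a Hofer distance of at most $C(1+\htop(\phi))$.
\item If $q$ is a $1$-Lipschitz homogeneous quasimorphism vanishing on $\T$, then $|q(\phi)|\le C\htop(\phi)$. In particular, two Lipschitz homogeneous Calabi quasimorphisms in the sense of \cite{EP} differ by at most a multiple of the entropy.
\end{enumerate}
\end{cor}

Earlier work on entropy in Hofer's geometry, such as \cite{AM,CM}, shows that chaos forced by given periodic orbits survives perturbation. Here chaos is deduced from the Hofer distance alone.

The proofs rest on an estimate in the braid group $B_k$. Call a product $\prod_{i\in I}\sigma_i^{\pm1}$ of standard generators a \emph{round} if $I$ contains no two consecutive integers. Let $T_k\subset B_k$ be the abelian subgroup generated by the full twists $\Delta_j^2$ of the first $j$ strands, $j\le k$. Let $\lambda(\beta)\ge1$ be the Nielsen--Thurston stretch factor of $\beta$.

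\begin{thm}\label{T:braid}
There is a constant $C$ such that, for all $k$, every $\beta\in B_k$ is the product of a conjugate of an element of $T_k$ and at most $Ck(1+\log\lambda(\beta))$ conjugates of rounds.
\end{thm}

For a fixed number of strands this is in the spirit of Dynnikov and Wiest \cite{DW}. What matters here is the linear dependence on $k$, because a round performed on $k$ disks filling the sphere has Hofer norm $O(1/k)$.

\medskip

Section~\ref{S:braids} collects elementary estimates for braids, and Section~\ref{S:qc} proves Theorem~\ref{T:braid} by means of quasiconformal maps. Section~\ref{S:cells} converts rounds into Hofer energy. Theorems~\ref{T:entropy} and~\ref{T:log} and the corollary are proved in Section~\ref{S:proof}. Other surfaces are discussed in Section~\ref{S:general}. From now on $C$ denotes universal constants, which may change from line to line.

\section{Braids of motions}\label{S:braids}

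For $\beta\in B_k$ let $|\beta|$ be the least number of conjugates of rounds whose product is $\beta$. This is a conjugation-invariant norm. Put
\[
 \ell(\beta)=\min_{t\in T_k}|t^{-1}\beta|.
\]
Since $T_k$ is a subgroup, $\ell(\beta\beta')\le\ell(\beta)+\ell(\beta')$ and $\ell(\beta^{-1})=\ell(\beta)$.

A \emph{permutation braid} is a positive braid in which any two strands cross at most once. It is determined by its permutation. The odd-even transposition sort \cite[\S5.3.4]{Kn} orders $k$ items in $k$ rounds and exchanges each pair at most once. Hence permutation braids have norm at most $k$.

A \emph{configuration} is a set of $k$ points in $\CC$, and a \emph{motion} is a path of configurations. List the points of a configuration in lexicographic order, first by real and then by imaginary part, and move the $j$-th point linearly to $j\in\CC$. No collisions occur. Closing up both ends of a motion in this way, we obtain its \emph{braid}. A motion which keeps the lexicographic order has trivial braid.

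Call a motion \emph{layered} if its points can be numbered so that at all times
\begin{equation}\label{E:layer}
 i<j\ \text{ and }\ \re z_i=\re z_j\quad\Longrightarrow\quad\im z_i<\im z_j .
\end{equation}

\begin{lm}\label{L:layer}
The braid of a layered motion has norm at most $2k$.
\end{lm}
\begin{proof}
The open set $X\subset\CC^k$ defined by \eqref{E:layer} is contractible: deform $\im z_j$ linearly to $j$, after which the real parts are unconstrained. The closing paths stay in $X$, since the real parts become distinct at once. So the closed-up motion is homotopic in $X$ to a concatenation of two paths meeting at $(1,\dots,k)$, along each of which the real parts vary linearly. On either path two points cross at most once, and by \eqref{E:layer} all crossings have the same sign. Each of the two braids is thus a permutation braid or the inverse of one.
\end{proof}

The following motions are layered.
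\begin{itemize}
\item Horizontal motions, and motions staying close enough to a given configuration. Number the points by imaginary part.
\item Motions along rays from the origin, if the values $\im z/|z|$ are distinct. Number the points by these values.
\item The \emph{sweep} of a configuration with distinct moduli. It moves every point along its circle $|z|=\mathrm{const}$ to the positive real axis, without leaving its closed upper or lower half-plane. Number the points by $|z|$ in the upper half-plane and by $-|z|$ in the lower one.
\end{itemize}

Let $w$ be an orientation-preserving homeomorphism of $\CC$ and $S$ a configuration. Join the identity to $w$ by an isotopy $w_t$. The braid of the motion $w_t(S)$ is well defined up to a power of $\Delta_k^2\in T_k$. We write $\ell(w,S)$ for the value of $\ell$ on it. Then
\begin{equation}\label{E:cocycle}
 \ell(w'w,S)\le\ell(w',wS)+\ell(w,S),
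\end{equation}
and $\ell(w,S)=0$ for translations. By Lemma~\ref{L:layer}, a small enough perturbation of $S$ changes $\ell(w,S)$ by at most $4k$.

\begin{lm}\label{L:radial}
Let $g$ be an orientation-preserving homeomorphism of $\CC$ fixing $0$, such that $|g|$ is strictly increasing on every ray from $0$. Then $\ell(g,S)\le10k$ for every configuration $S$.
\end{lm}
\begin{proof}
At the cost of $4k$ we may assume that $0\notin S$, that the values $\im z/|z|$, $z\in S$, are distinct, and that so are the values $|g(z)|$. Write $g=g_1g_2$ with $g_2(z)=|g(z)|\,z/|z|$. The homeomorphism $g_2$ is isotopic to the identity along rays, so $\ell(g_2,S)\le2k$.

The homeomorphism $g_1$ preserves every circle centered at $0$. Scaling its angular displacement gives an isotopy to the identity with the same property. The resulting motion of $g_2S$, completed by sweeps at both ends, is a loop in the torus of configurations with the given moduli. The fundamental group of this torus is generated by the loops in which one point goes around its circle. Their braids are $\Delta_j^2\Delta_{j-1}^{-2}\in T_k$. Hence $\ell(g_1,g_2S)\le4k$.
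\end{proof}

The next lemma uses a braid version of Sikorav's trick \cite{Si}. It provides the gain which drives our induction.

\begin{lm}\label{L:disks}
Let $f_t$ be an isotopy from the identity to $f$ which is stationary outside a union of pairwise disjoint closed disks centered on the real axis. Let $S'$ be the part of $S$ lying in these disks, and $n=\#S'$. Then
\[
 \ell(f,S)\le7k+\frac{2n}{k}\,\ell(f,S').
\]
\end{lm}
\begin{proof}
We may assume $n\ge1$. Push the points of $S\setminus S'$ vertically away from the real axis, beyond the heights of the disks which meet $S$. They enter no disk, and the lexicographic order is unchanged. Then translate $S'$ far to the left. This is a horizontal motion. It follows that the braid of $f_t(S)$ equals $x\,\iota_1(\beta)\,x'$ with $|x|,|x'|\le2k$. Here $\beta\in B_n$ is the braid of $f_t(S')$, and $\iota_j:B_n\to B_k$ is the embedding on the $j$-th block of $n$ consecutive strands, $1\le j\le m=\lfloor k/n\rfloor$.

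Write $\beta=te$ with $t\in T_n$ and $|e|=\ell(f,S')$. Note that $\iota_1(t)\in T_k$. Split $e=e_1\cdots e_m$ with $|e_j|\le\lceil|e|/m\rceil$. Rounds in different blocks can be performed together, so $\prod_j\iota_j(e_j)$ has norm at most $\lceil|e|/m\rceil$. Let $\sigma$ be a permutation braid which shifts the blocks cyclically, so that $\sigma\iota_j(\cdot)\sigma^{-1}=\iota_{j+1}(\cdot)$ for $j<m$. For $y=\prod_{j<m}\iota_j(e_{j+1}\cdots e_m)$ we have
\[
 \iota_1(e)\cdot\sigma y\sigma^{-1}y^{-1}=\prod_{j=1}^m\iota_j(e_j).
\]
The commutator has norm at most $2|\sigma|\le2k$, and $m\ge k/2n$. Therefore $|\iota_1(e)|\le\frac{2n}{k}|e|+3k$.
\end{proof}

\section{Quasiconformal bound}\label{S:qc}

We recall the facts about quasiconformal homeomorphisms of $\CC$ that we need (see \cite{Ah}).
\begin{itemize}
\item Every measurable function with $L^\infty$ norm less than $1$ is the Beltrami coefficient of such a map. If the coefficients of $W$ and $W'$ agree on a set $E$, then that of $W'W^{-1}$ vanishes almost everywhere on $W(E)$.
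\item For $K_0>1$, a $K$-quasiconformal map is a composition of at most $1+\log K/\log K_0$ maps which are $K_0$-quasiconformal.
\item $K$-quasiconformal maps fixing $0$ and $1$ converge to the identity locally uniformly as $K\to1$.
\end{itemize}

Fix a universal $\eps\le1/100$, small enough for the proof of Lemma~\ref{L:lacunary}. By the last fact there is $K_0\in(1,\sqrt2]$ such that for every $K_0$-quasiconformal $w$ and all $p\ne q$
\begin{equation}\label{E:affine}
 |w(z)-A(z)|\le\eps\,|w(q)-w(p)|\qquad\text{for }|z-p|\le2|q-p|,
\end{equation}
where $A$ is the complex affine map agreeing with $w$ at $p$ and $q$. We write $D(z,r)$ for an open disk.

\begin{lm}\label{L:lacunary}
Let $Q\subset\CC\setminus\{0\}$ be a set in which the moduli of any two points differ by a factor of at least $2$. Let $u$ be a $K_0$-quasiconformal map fixing $0$, whose Beltrami coefficient vanishes outside $\bigcup_{q\in Q}D(q,|q|/50)$. Suppose that exactly $n$ points of the configuration $S$ lie in the disks $U_q=\overline D(q,|q|/10)$. Then there are a $2$-quasiconformal map $f$ and a configuration $S'$ of $n$ points with
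\[
 \ell(u,S)\le37k+\frac{2n}{k}\,\ell(f,S').
\]
\end{lm}
\begin{proof}
The disks $U_q$ lie in the pairwise disjoint annuli $0.9|q|\le|z|\le1.1|q|$. If $z\ne0$ is outside all the disks $D(q,|q|/25)$, then $u$ is holomorphic on $D(z,|z|/100)$. Cauchy's estimate and \eqref{E:affine}, applied to the pair $0,z$, give
\[
 |u'(z)-u(z)/z|\le100\,\eps\,|u(z)/z| .
\]
Put $A_q(z)=u(q)z/q$. By \eqref{E:affine}, $|u-A_q|\le\eps|u(q)|$ on $U_q$. Fix a smooth cutoff $\chi$, supported in $D(1,1/10)$ and equal to $1$ near $\overline D(1,1/25)$. Define
\[
 g(z)=u(z)+\sum_{q\in Q}\chi(z/q)\,\bigl(A_q(z)-u(z)\bigr).
\]
The map $g$ is smooth on $\CC\setminus\{0\}$, and there the two estimates above give
\[
 |g/u-1|\le C\eps,\qquad \|Dg(z)-g(z)/z\|\le C\eps\,|g(z)/z|,
\]
where a complex number is regarded as a linear map. For small $\eps$, then, $g$ is a proper local diffeomorphism of $\CC\setminus\{0\}$ homotopic to $u$. Hence it is a homeomorphism of $\CC$. Moreover it is $\sqrt2$-quasiconformal, and $|g|$ increases strictly along rays.

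The map $f_0=g^{-1}u$ is $2$-quasiconformal and is the identity outside the disks $U_q$. Let $\Phi$ be a homeomorphism which rotates each circle centered at $0$, and which on the annulus containing $U_q$ is the rotation taking $q$ to $|q|$. Then $f=\Phi f_0\Phi^{-1}$ is again $2$-quasiconformal. It is the identity outside the disks $\Phi(U_q)$, which are centered on the real axis. Alexander's trick in each disk gives an isotopy as in Lemma~\ref{L:disks}. Finally $u=g\,\Phi^{-1}f\,\Phi$, and Lemma~\ref{L:radial} applies to $g$ and $\Phi^{\pm1}$. We conclude by \eqref{E:cocycle}.
\end{proof}

\begin{prop}\label{P:qc}
For every $K$-quasiconformal map $w$ and every configuration $S$ of $k$ points,
\[
 \ell(w,S)\le Ck(1+\log K).
\]
\end{prop}
\begin{proof}
By factorization and \eqref{E:cocycle}, it is enough to find a universal $M$ such that $\ell(w,S)\le Mk$ for $K_0$-quasiconformal $w$. We use induction on $k$, the case $k=1$ being trivial. Let $a$ be a universal integer such that every $2$-quasiconformal map is a composition of $a$ maps which are $K_0$-quasiconformal. The constants $\delta\in(0,1/2)$ and $M$ are chosen at the end. None of the other constants depends on them.

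\medskip
\emph{Step 1: centers.} For $s\in S$ let $r(s)\ge0$ be the least radius for which the closed disk about $s$ contains at least $\delta k$ points of $S$. Go through $S$ in order of increasing $r(s)$, and select a point if its closed disk misses those of the points already selected. The set $P$ of selected points has at most $1/\delta$ elements.

Put $\rho(z)=\dist(z,P)$. By construction $\rho(s)\le2r(s)$ on $S$. If the disk $D(z,\rho(z)/6)$ contains some $s\in S$, then it lies in $D(s,\rho(s)/2)\subset D(s,r(s))$. Therefore
\begin{equation}\label{E:light}
 \#\bigl(S\cap D(z,\rho(z)/6)\bigr)<\delta k\qquad\text{for all }z\notin P .
\end{equation}

\emph{Step 2: a Whitney covering.} Let $Z\subset\CC\setminus P$ be a maximal set for which the disks $D(z,\rho(z)/300)$ are disjoint. As $\rho$ is $1$-Lipschitz, the disks $D(z,\rho(z)/100)$, $z\in Z$, cover $\CC\setminus P$. Assign to each $z\in Z$ a nearest point $p(z)\in P$. Comparing areas, we see that:
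\begin{itemize}
\item each point of $\CC$ lies in at most $C$ of the disks $D(z,\rho(z)/6)$, $z\in Z$;
\item for $p\in P$ and $j\in\ZZ$, at most $C$ points $z\in Z$ have $p(z)=p$ and $4^j\le\rho(z)<4^{j+1}$.
\end{itemize}
By the second property, $Z$ splits into at most $C/\delta$ classes such that, within a class, $p(z)$ is constant and any two values of $\rho$ differ by a factor of at least $4$.

Call the left side of \eqref{E:light} the weight of $z$. By the first property, the total weight of $Z$ is at most $Ck$. Divide each class into parts of weight less than $2\delta k$, all but one of which have weight at least $\delta k$. We obtain a partition $Z=Z_1\sqcup\dots\sqcup Z_J$ with $J\le C_1/\delta$, where $C_1\ge1$ is universal. Put
\[
 E_i=\bigcup_{z\in Z_i}D(z,\rho(z)/100).
\]

\emph{Step 3: factorization.} Let $W_i$ be a $K_0$-quasiconformal map whose Beltrami coefficient equals that of $w$ on $E_1\cup\dots\cup E_i$ and vanishes elsewhere. We take $W_0=\mathrm{id}$ and $W_J=w$. Then $w=w_J\cdots w_1$, where $w_i=W_iW_{i-1}^{-1}$ is $K_0$-quasiconformal and its coefficient vanishes outside $W_{i-1}(E_i)$.

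Fix $i$, write $W=W_{i-1}$, and let $p$ be the common value of $p(z)$ on $Z_i$. After translations we may assume $W(p)=0$ and $w_i(0)=0$. For $z\in Z_i$ and $q=W(z)$, apply \eqref{E:affine} to $W$ and the pair $p,z$. It gives
\[
 W\bigl(D(z,\rho(z)/100)\bigr)\subset D(q,|q|/50),\qquad
 W\bigl(D(z,\rho(z)/6)\bigr)\supset\overline D(q,|q|/10).
\]
It also gives $|W(z')|\le(1/4+\eps)|q|\le|q|/2$ for $z'\in Z_i$ with $\rho(z')<\rho(z)$. Hence Lemma~\ref{L:lacunary} applies to $w_i$, the set $Q=W(Z_i)$ and the configuration $WS$, with $n<2\delta k<k$. By induction $\ell(f,S')\le aMn$, so
\[
 \ell(w_i,W_{i-1}S)\le37k+8aM\delta^2k .
\]
Summing over $i$ we get
\[
 \ell(w,S)\le\bigl(37C_1/\delta+8aC_1\delta M\bigr)k .
\]
This is at most $Mk$ for $\delta=1/(16aC_1)$ and $M=74C_1/\delta$.
\end{proof}

We restate this in terms of mapping classes. The compactly supported mapping class group of $(\CC,S)$ is isomorphic to $B_k$, canonically up to conjugation. So the norm $|\cdot|$ is defined on it. A \emph{nest} is a system $c=(c_1,\dots,c_k)$ of disjoint simple closed curves in $\CC\setminus S$ such that $c_j$ encloses $c_{j-1}$ and exactly $j$ points of $S$. The Dehn twists along a nest generate a conjugate of $T_k$, which contains the center of $B_k$ when $k\ge3$. Let $\ell_c(\beta)$ be the distance from $\beta$ to this subgroup with respect to $|\cdot|$.

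For a mapping class of a punctured sphere, $\lambda$ denotes the largest stretch factor, per iterate, of the pseudo-Anosov pieces of its Nielsen--Thurston decomposition. If there are no such pieces, $\lambda=1$. For a braid, the punctures are $S\cup\{\infty\}$. We use a theorem of Bers \cite{Be}: for every $K>\lambda^2$ there is a conformal structure of finite type for which the class contains a $K$-quasiconformal map.

\begin{cor}\label{C:nest}
Let $\beta$ be a compactly supported mapping class of $(\CC,S)$, with $k\ge3$.
\begin{enumerate}
\item If $\beta$ is represented, modulo the center, by a $K$-quasiconformal map, and the nest $c$ consists of circles centered at $0$, then $\ell_c(\beta)\le Ck(1+\log K)$.
\item There is a nest $c$ with $\ell_c(\beta)\le Ck(1+\log\lambda(\beta))$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) The twists along $c$ generate $x^{-1}T_kx$, where $x$ is the braid of the sweep of $S$. As $|x|\le2k$, we have $\ell_c(\beta)\le\ell(\beta)+4k$. Apply Proposition~\ref{P:qc}.

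(2) By Bers' theorem and uniformization, $\beta$ is conjugate modulo the center to the class of a $2\lambda(\beta)^2$-quasiconformal map of $\CC$ preserving some configuration. Place the origin so that the points of this configuration have distinct moduli. Apply (1) and pull the circles back.
\end{proof}

Part (2) is Theorem~\ref{T:braid}, the case $k\le2$ being trivial.

\section{Hofer energy of a braid}\label{S:cells}

We shall compare the Hofer metrics of different area forms on $S^2$. The form is indicated by a subscript. The tool is Moser's argument \cite{Mo}, in the following quantitative form.

\begin{lm}\label{L:moser}
Let $\psi$ preserve two area forms $\Omega_0,\Omega_1$ on $S^2$. Put $\Omega_t=(1-t)\Omega_0+t\Omega_1$, and let $\alpha_t$ be a smooth family of primitives of $\Omega_1-\Omega_0$. Write $\psi^*\alpha_t-\alpha_t=dF_t$. Let $u_t$ be the flow of the field $X_t$ defined by $\iota_{X_t}\Omega_t=-\alpha_t$, and let $u=u_1$. Then $u^*\Omega_1=\Omega_0$ and
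\[
 d_{\Omega_0}(\psi,u^{-1}\psi u)\le\max_t\osc F_t .
\]
\end{lm}
\begin{proof}
As usual, $u_t^*\Omega_t=\Omega_0$. The isotopy $u_t'=\psi^{-1}u_t\psi$ is the flow of the field $X_t'$ defined by $\iota_{X_t'}\Omega_t=-\psi^*\alpha_t$, and $u_t'^*\Omega_t=\Omega_0$ too. The isotopy $u_t'^{-1}u_t=\psi^{-1}u_t^{-1}\psi u_t$ is generated by $u_t'^*(X_t-X_t')$. The contraction of this field with $\Omega_0$ is $d(F_t\circ u_t')$.
\end{proof}

Let $N$ be the north pole. We identify $S^2\setminus\{N\}$ with $\CC$ by stereographic projection. A \emph{system of cells} consists of $k$ area-preserving embeddings $e_1,\dots,e_k$ of a closed Euclidean disk of radius $\rho$ into $S^2\setminus\{N\}$, with disjoint images and with $200(k+1)\rho^2<1$. The embeddings are assumed to extend slightly beyond the disk. Let $S$ be the set of centers of the cells.

Let $\G\subset\Ham(S^2)$ be the group of maps $g$ which are the identity near $N$ and satisfy $ge_j=e_{\pi(j)}$ near the disk, for some permutation $\pi$. Each $g\in\G$ defines a mapping class of $(\CC,S)$, which we call its braid.

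Fix once and for all a smooth $2$-form $\nu_0\ge0$ of integral $1$ with compact support in the open unit disk. Transplant it to each cell by rescaling and $e_j$, and let $\nu$ be $1/k$ times the sum of these forms. The area forms
\[
 \omega_s=(1-s)\nu+s\omega,\qquad0<s\le1,
\]
have total area $1$ and are preserved by $\G$. For small $s$, the cells carry almost all of the area.

By a \emph{twist} in an annulus with coordinates $(a,\vartheta)$, where $\vartheta\in\RR/\ZZ$ and $\omega=da\wedge d\vartheta$, we mean a map $(a,\vartheta)\mapsto(a,\vartheta+f(a))$ which is the identity near the boundary.

\begin{prop}\label{P:cells}
Let $\psi\in\G$ have braid $\beta$, and let $c$ be a nest. Take disjoint annular neighborhoods $A_j$ of the curves $c_j$, disjoint from the cells and from $N$, with coordinates as above. Then there is a product $\Theta$ of twists in the $A_j$ such that for all small $s$
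\[
 d_{\omega_s}(\psi,\Theta)\le C\,(1+\ell_c(\beta)/k).
\]
\end{prop}
\begin{proof}
Put $\|g\|_*=\limsup_{s\to0}\|g\|_{\omega_s}$. This function on $\G$ is symmetric, subadditive and conjugation invariant.

\medskip
\emph{Step 1: null maps.} Call $g\in\G$ null if it is isotopic to the identity with compact support in the complement of the cells and $N$. By Moser's theorem the isotopy can be taken to preserve $\omega$. It is then generated by a Hamiltonian $H_t$ on $S^2$ which is constant on each cell. With respect to $\omega_s$ it is generated by $sH_t$. Thus $\|g\|_*=0$.

\medskip
\emph{Step 2: rounds.} By Moser's theorem there is an area-preserving embedding of the rectangle $[0,10(k+1)\rho]\times[-10\rho,10\rho]$ into $S^2\setminus\{N\}$ under which the maps $e_j$ become the translations by $(10j\rho,0)$. We work in these coordinates $(x,y)$ and use the row of cells to identify the mapping class group with $B_k$. Let
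\[
 V_i=[(10i-4)\rho,(10i+14)\rho]\times[-4\rho,4\rho].
\]
This rectangle contains cells $i$ and $i+1$. Let $h_i\in\G$ be a map supported in the interior of $V_i$ with braid $\sigma_i$. We take all the $h_i$ to be rescaled translates of one universal model. A round then lifts to a product $g=\prod_{i\in I}h_i^{\pm1}$ of maps with disjoint supports. We claim that
\begin{equation}\label{E:round}
 \|g\|_*\le C/k .
\end{equation}

Let $\nu'$ be the translate of $\nu$ by $(0,6\rho)$, and put $\omega_s'=(1-s)\nu'+s\omega$. On the rectangles $V_i$ we have $\omega_s'=s\omega$. So $g$ preserves $\omega_s'$, and $\|g\|_{\omega_s'}\to0$ as $s\to0$. Integrating the density of $\nu-\nu'$ in the $y$ direction gives a compactly supported primitive $\alpha$ of this form. On each $V_i$, the form $k\alpha$ is a rescaled translate of a universal one. Hence $g^*\alpha-\alpha=dF$, where $F$ vanishes outside the $V_i$ with $i\in I$, and on each of them $kF$ is a rescaled translate of one of two universal functions. So $\osc F\le C/k$. Apply Lemma~\ref{L:moser} to $\Omega_0=\omega_s'$, $\Omega_1=\omega_s$ and the primitive $(1-s)\alpha$. It gives
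\[
 \|g\|_{\omega_s}=\|u^{-1}gu\|_{\omega_s'}\le\|g\|_{\omega_s'}+C/k,
\]
which proves \eqref{E:round}. Since $\G\to B_k$ is onto, every braid $e$ has a lift $\hat e\in\G$ with $\|\hat e\|_*\le C|e|/k$.

\medskip
\emph{Step 3: framings.} Modulo null maps, the kernel of $\G\to B_k$ is the group $\ZZ^k$ generated by the Dehn twists $t_1,\dots,t_k$ around the individual cells. Conjugation permutes these generators as it permutes the cells. So, modulo null maps,
\[
 \psi=\Theta_0\cdot t_1^{n_1}\cdots t_k^{n_k}\cdot\hat e,
\]
where $\Theta_0$ is a product of twists in the $A_j$ and $\|\hat e\|_*\le C\ell_c(\beta)/k$.

One of the $t_j$, say $t_{j_0}$, is the Dehn twist along $c_1$. Choose a permutation braid inducing a $k$-cycle, and a lift $\hat\sigma$ of it with $\|\hat\sigma\|_*\le C$. Every element of $\ZZ^k$ with zero sum of coordinates is a commutator of $\hat\sigma$ with an element of $\ZZ^k$. So $t_1^{n_1}\cdots t_k^{n_k}$ differs from $t_{j_0}^{\,n_1+\dots+n_k}$ by an element with $\|\cdot\|_*\le2C$. Absorb this power of $t_{j_0}$ into the twist in $A_1$ to obtain $\Theta$.
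\end{proof}

\section{Entropy bound}\label{S:proof}

We use three results from dynamics.
\begin{itemize}
\item For a $C^\infty$-dense set of $\phi\in\Ham(S^2)$, the measure $\omega$ is a weak limit of $\phi$-invariant probability measures with finite support (Prasad \cite[Theorem~1.1]{Pr}). We call such maps \emph{equidistributing}.
\item Topological entropy is upper semicontinuous in the $C^\infty$ topology (Yomdin \cite{Yo}, Newhouse \cite{Ne}).
\item If a diffeomorphism $\phi$ of $S^2$ preserves a finite set, then its mapping class relative to this set satisfies $\log\lambda\le\htop(\phi)$ (see \cite[Expos\'e~10]{FLP} and \cite{Bo}).
\end{itemize}

The next proposition inflates the periodic points of $\phi$ into cells at a bounded cost. Its last part uses the description of the action function as an average winding number, which goes back to Fathi and to Gambaudo and Ghys \cite{GG}.

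\begin{prop}\label{P:inflate}
Let $\phi\in\Ham(S^2)$ be equidistributing, with $\phi(N)=N$, and put $\Lambda=\|D\phi\|_\infty$. There are a system of $k\ge3$ cells and a map $\psi\in\G$ such that:
\begin{enumerate}
\item $d(\phi,\psi)\le1$ and $\log\|D\psi\|_\infty\le C(1+\log\Lambda)$;
\item the braid $\beta$ of $\psi$ satisfies $\log\lambda(\beta)\le\htop(\phi)$;
\item the cells have pairwise disjoint ranges of heights;
\item for every $s\in(0,1]$ there is a diffeomorphism $u$ which takes latitude circles to latitude circles and satisfies
\[
 u^*\omega_s=\omega,\qquad d(\psi,u^{-1}\psi u)\le1 .
\]
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: primitives.} For $y\in S^2$ let $\alpha_y=\frac1{2\pi}*d\log|\cdot-y|$, where $|\cdot-y|$ is the chordal distance to $y$. Then $d\alpha_y=\delta_y-\omega$. For a smooth probability measure $\mu$, the smooth form $\alpha_\mu=\int\alpha_y\,d\mu(y)$ is a primitive of $\mu-\omega$. By symmetry $\alpha_\omega=0$.

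Let $\gamma$ be a smooth regular arc of length $l$ and total absolute geodesic curvature $\kappa$. For $y\notin\gamma$ put $I(\gamma,y)=\int_\gamma\alpha_y$. Then
\begin{equation}\label{E:angle}
 |I(\gamma,y)|\le\frac{Cl}{\dist(y,\gamma)}\qquad\text{and}\qquad|I(\gamma,y)|\le C(1+l+\kappa).
\end{equation}
The first bound is clear. For the second, cut $\gamma$ into at most $C(1+l+\kappa)$ short pieces, each a graph over a line in a stereographic coordinate $\zeta$ centered on that piece. In such a coordinate, $2\pi\alpha_y$ is $d\arg(\zeta-\zeta(y))$ plus a smooth form independent of $y$. A graph misses some ray from $\zeta(y)$, so the argument changes along it by at most $2\pi$.

Let $\mathcal K$ be the family consisting of the arcs of latitude circles, the minimizing geodesic segments, and the images of these segments under $\phi$. With degenerate arcs allowed, it is compact in the $C^1$ topology. By \eqref{E:angle}, $I$ is bounded on it. Moreover $I$ is continuous at $(\gamma,y)$ when $y\notin\gamma$, and arcs have zero area. Hence, if $\gamma_n\to\gamma$ in $\mathcal K$ and smooth measures $\mu_n$ tend weakly to $\omega$, then
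\[
 \int_{\gamma_n}\alpha_{\mu_n}=\int I(\gamma_n,y)\,d\mu_n(y)\longrightarrow\int_\gamma\alpha_\omega=0 .
\]
Let $\eta>0$ be small, depending only on $\Lambda$; it is specified in Step~4. We can choose a weakly open neighborhood $\mathcal U$ of $\omega$ such that:
\begin{itemize}
\item $|\int_\gamma\alpha_\mu|\le\eta$ for all $\gamma\in\mathcal K$ and all smooth $\mu\in\mathcal U$;
\item every $\mu\in\mathcal U$ gives mass at most $C\eta$ to the $\eta$-neighborhood of any great circle.
\end{itemize}

Choose a finite invariant set $P\subset S^2\setminus\{N\}$ with at least three points, and positive integers $n_p$ constant along orbits, such that
\[
 \mu_P=\frac1k\sum_{p\in P}n_p\delta_p\in\mathcal U,\qquad k=\sum_{p\in P}n_p .
\]
This is possible because $\phi$ is equidistributing: discard the atom at $N$, whose mass tends to zero, and approximate the other weights by rational numbers. Put $P^+=P\cup\{N\}$ and $n_N=0$.

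\medskip
\emph{Step 2: making the map rigid near $P^+$.} Choose a positive orthonormal frame at each point of $P^+$, with no two frames related by a rotation about the vertical axis. Let $R_p$ be the rotation of $S^2$ taking the frame at $p$ to the frame at $\phi(p)$. The product of these rotations around any orbit is the identity. In particular $R_N=\mathrm{id}$.

Take a Darboux chart centered at $p$ and isometric at $p$. In it, write the germ $\phi^{-1}R_p$ as $A\circ f$, with $A$ linear, $\|A\|\le\Lambda$ and $Df(0)=\mathrm{id}$. Join the identity to $f$ by the germs $f(t\,\cdot)/t$. Then join $f$ to $Af$ by $A_tf$, where $A_t$ is the path given by the polar decomposition of $A$. Normalize the generating Hamiltonians to vanish at $0$. In the first stage they are $O(|x|^3)$. In the second stage they are quadratic forms of norm at most $C(1+\log\Lambda)$.

For small $r>0$, multiply these Hamiltonians by $\chi(x/2\Lambda r)$, where $\chi$ is a fixed cutoff equal to $1$ on the unit disk. Let $v$ be the product over $p\in P^+$ of the resulting time-one maps, and put $\psi=\phi v$. If the chart is rescaled by $1/r$ and $r\to0$, then $v$ converges in $C^\infty$ to the map generated by the cut-off quadratic forms. This limit depends only on $A$. Hence there is $L=L(\Lambda)$ such that for all small $r$:
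\begin{itemize}
\item $v$ fixes $P^+$ and is supported in the disjoint balls $B(p,Lr)$, $p\in P^+$;
\item $\psi=R_p$ on $B(p,r)$;
\item $\log\|Dv\|_\infty\le C(1+\log\Lambda)$ and $\|D^2v\|_\infty\le L/r$.
\end{itemize}
Also $\|v\|\to0$ as $r\to0$. This gives (1).

\medskip
\emph{Step 3: the cells.} Choose a $\psi$-invariant set $S$ with $n_p$ points in each ball $B(p,r)$. By our choice of frames, a generic such set has distinct heights. Surround its points by very small cells inside these balls, parametrized equivariantly under $\psi$. Then $\psi\in\G$ and (3) holds. For small $r$ we have $\nu\in\mathcal U$.

The map $\psi$ permutes the balls $B(p,r)$ and is periodic on their union. On the complement it represents the mapping class of $\phi$ relative to $P^+$. So $\beta$ has the same stretch factor as this class, and (2) follows.

\medskip
\emph{Step 4: the action function.} Put $\alpha=\alpha_\nu$ and write $\psi^*\alpha-\alpha=dF$. For a minimizing geodesic $\gamma$ from $x'$ to $x$,
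\[
 F(x)-F(x')=\int_{\psi\gamma}\alpha-\int_\gamma\alpha .
\]
The integrals of $\alpha$ over $\gamma$ and over $\phi\gamma$ are at most $\eta$ in absolute value. The arcs $\psi\gamma$ and $\phi\gamma$ differ only on the images of the segments $\gamma_p=\gamma\cap B(p,Lr)$.

By Step~2, the arcs $\psi\gamma_p$ and $\phi\gamma_p$ lie within $O(r)$ of $\phi(p)$ and have length $O(r)$. For small $r$ their total curvature is bounded in terms of $\Lambda$ alone. Use the second bound of \eqref{E:angle} for $y\in B(\phi(p),r)$, a ball of $\nu$-mass $n_p/k$, and the first bound for $y$ in the other balls. It follows that the integral of $\alpha$ over either arc is at most $L'n_p/k+O(r)$ in absolute value. Here $L'$ depends only on $\Lambda$, while the term $O(r)$ may depend on $P$ but not on $\gamma$.

Only points $p$ within $Lr<\eta$ of $\gamma$ contribute, and their total $\mu_P$-mass is at most $C\eta$. Thus
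\[
 \osc F\le2\eta+CL'\eta+O(r).
\]
We choose $\eta\le1/16$ depending on $L'$, and then $r$, so that $\osc F\le1/2$.

\medskip
\emph{Step 5: proof of (4).} Put $\alpha^0=(1-s)\alpha$, which is a primitive of $\omega_s-\omega$. Write $\Omega_t=\omega+t\,d\alpha^0=m_t\,\omega$. Let $\xi$ be the vector field generating the rotations $R^\vartheta$, $\vartheta\in\RR/\ZZ$, about the vertical axis. Denote averages over these rotations by a bar. The smooth function
\[
 f_t=\alpha^0(\xi)-\overline{\alpha^0(\xi)}\;m_t/\overline{m_t}
\]
has zero average on every latitude circle. Its integral over any arc of such a circle is at most $2\eta$ in absolute value. So the smooth function $G_t=\int_0^1\vartheta\,f_t\circ R^\vartheta\,d\vartheta$ satisfies $dG_t(\xi)=f_t$, $\overline{G_t}=0$ and $|G_t|\le2\eta$.

Apply Lemma~\ref{L:moser} with the primitives $\alpha_t=\alpha^0-dG_t$. The corresponding functions $F_t=(1-s)F-G_t\circ\psi+G_t$ have oscillation at most $1/2+8\eta\le1$. Furthermore
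\[
 \omega(X_t,\xi)=-\alpha_t(\xi)/m_t=-\overline{\alpha^0(\xi)}\big/\overline{m_t}
\]
depends only on the height. Since $\omega(\cdot,\xi)$ is a constant multiple of $dx_3$, the flow of $X_t$ takes latitude circles to latitude circles.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:entropy} and~\ref{T:log}]
A small enough $C^\infty$ perturbation moves $\phi$ by at most $1$ in Hofer's metric. It raises $\htop(\phi)$ and $\log\|D\phi\|_\infty$ by at most $1$. So we may assume that $\phi$ is equidistributing. It has a fixed point, and after conjugating by a rotation we may assume that this point is $N$. Rotations have bounded Hofer norm, so the conjugation changes $d(\phi,\T)$ by a bounded amount.

Take the cells, $\psi$ and $\beta$ from Proposition~\ref{P:inflate}. Given a nest $c$ avoiding the cells, take $\Theta$ and a small $s$ from Proposition~\ref{P:cells}. Then take $u$ from Proposition~\ref{P:inflate}(4). Since $u^*\omega_s=\omega$,
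\begin{equation}\label{E:final}
\begin{split}
 d(\phi,u^{-1}\Theta u)&\le d(\phi,\psi)+d(\psi,u^{-1}\psi u)+d_{\omega_s}(\psi,\Theta)\\
 &\le C\,(1+\ell_c(\beta)/k).
\end{split}
\end{equation}

For Theorem~\ref{T:entropy}, use the nest of Corollary~\ref{C:nest}(2), isotoped off the cells. The right side of \eqref{E:final} is then at most $C(1+\htop(\phi))$. On the annuli $A_j$ we have $\omega_s=s\omega$. So $u^{-1}\Theta u$ is a product of twists in the nested disjoint annuli $u^{-1}(A_j)$. By Moser's theorem, some element of $\Ham(S^2)$ carries these annuli, with their coordinates, to bands of latitude circles with the standard coordinates. It conjugates $u^{-1}\Theta u$ to a map $(x_3,\vartheta)\mapsto(x_3,\vartheta+f(x_3))$ which is the identity near the poles. Such a map belongs to $\T$.

For Theorem~\ref{T:log}, use Proposition~\ref{P:inflate}(3) to choose a nest of latitude circles, and let the $A_j$ be standard bands. In the stereographic coordinate, $\psi$ is $\|D\psi\|_\infty^2$-quasiconformal. By Corollary~\ref{C:nest}(1), the right side of \eqref{E:final} is at most $C(1+\log\|D\phi\|_\infty)$. The map $u^{-1}\Theta u$ preserves $\omega$ and every latitude circle, and is the identity near the poles. So it belongs to $\T$.
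\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
(1) Autonomous maps of a surface have zero entropy \cite{Y}, which gives the left inequality. For the right one, apply Theorem~\ref{T:entropy} to $\psi$ and use the triangle inequality.

(2) The map $g\tau g^{-1}$ preserves the equator $g(\{x_3=0\})$.

(3) Homogeneous quasimorphisms are conjugation invariant. So Theorem~\ref{T:entropy}, applied to $\phi^n$, gives $n|q(\phi)|\le C(1+n\htop(\phi))$. Let $n\to\infty$. For the last claim, note that a function of the height which vanishes on the equator is a uniform limit of sums of two functions of the height supported in the two open hemispheres. The two flows commute and have displaceable supports. Hence all Lipschitz homogeneous Calabi quasimorphisms agree on $\T$.
\end{proof}

\section{Generalizations}\label{S:general}

Theorem~\ref{T:entropy} does not extend to all closed surfaces. In genus at least four, Polterovich and Shelukhin \cite{PS1} construct egg-beater maps $\phi_a$, for a sequence $a\to\infty$, whose distance from the autonomous maps grows linearly in $a$. Each $\phi_a$ is a composition of two shears of strength $O(a)$, so its entropy is only $O(\log a)$. We do not know whether a bound exponential in the entropy holds in positive genus, if autonomous maps are replaced by maps of zero entropy. We have also not treated compactly supported maps of the disk, for which Proposition~\ref{P:inflate} would need a version with boundary.

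\medskip

The additive constant in Theorem~\ref{T:entropy} cannot be dropped. Khanevsky \cite{Kh2} constructs integrable maps, which have zero entropy, outside the Hofer closure of $\Aut$. His work is motivated by Katok's question whether conservative systems of zero entropy are limits of integrable ones, and Theorem~\ref{T:entropy} is a large-scale statement of the same kind. Our method leaves the small scale open: is the Hofer distance from $\phi\in\Ham(S^2)$ to the set of maps of zero entropy at most $C\htop(\phi)$?

\begin{thebibliography}{99}

\bibitem{Ah} L.~Ahlfors, \emph{Lectures on quasiconformal mappings}, 2nd ed., Amer. Math. Soc., 2006.

\bibitem{AM} M.~Alves and M.~Meiwes, \emph{Braid stability and the Hofer metric}, arXiv:2112.11351.

\bibitem{Be} L.~Bers, \emph{An extremal problem for quasiconformal mappings and a theorem by Thurston}, Acta Math. 141 (1978), 73--98.

\bibitem{Bo} P.~Boyland, \emph{Topological methods in surface dynamics}, Topology Appl. 58 (1994), 223--298.

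\bibitem{BFPS} L.~Buhovsky, B.~Feuerstein, L.~Polterovich and E.~Shelukhin, \emph{A dichotomy for the Hofer growth of area preserving maps on the sphere via symmetrization}, arXiv:2408.08854.

\bibitem{CM} A.~Chor and M.~Meiwes, \emph{Hofer's geometry and topological entropy}, arXiv:2112.04955.

\bibitem{DW} I.~Dynnikov and B.~Wiest, \emph{On the complexity of braids}, J. Eur. Math. Soc. 9 (2007), 801--840.

\bibitem{EP} M.~Entov and L.~Polterovich, \emph{Calabi quasimorphism and quantum homology}, Int. Math. Res. Not. (2003), 1635--1676.

\bibitem{FLP} A.~Fathi, F.~Laudenbach and V.~Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67, 1979.

\bibitem{GG} J.-M.~Gambaudo and \'E.~Ghys, \emph{Enlacements asymptotiques}, Topology 36 (1997), 1355--1379.

\bibitem{Kh1} M.~Khanevsky, \emph{Hofer's metric on the space of diameters}, arXiv:0907.1499.

\bibitem{Kh2} M.~Khanevsky, \emph{A gap in the Hofer metric between integrable and autonomous Hamiltonian diffeomorphisms on surfaces}, arXiv:2205.03492.

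\bibitem{Kn} D.~Knuth, \emph{The art of computer programming, Vol.~3: Sorting and searching}, 2nd ed., Addison-Wesley, 1998.

\bibitem{Mo} J.~Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965), 286--294.

\bibitem{Ne} S.~Newhouse, \emph{Continuity properties of entropy}, Ann. of Math. 129 (1989), 215--235.

\bibitem{PS1} L.~Polterovich and E.~Shelukhin, \emph{Autonomous Hamiltonian flows, Hofer's geometry and persistence modules}, Selecta Math. 22 (2016), 227--296.

\bibitem{PS2} L.~Polterovich and E.~Shelukhin, \emph{The space of equators has infinite Hofer's diameter}, arXiv:2610.31940.

\bibitem{Pr} R.~Prasad, \emph{Generic equidistribution of periodic orbits for area-preserving surface maps}, arXiv:2112.14601.

\bibitem{Si} J.-C.~Sikorav, \emph{Syst\`emes hamiltoniens et topologie symplectique}, ETS Editrice, Pisa, 1990.

\bibitem{Yo} Y.~Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987), 285--300.

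\bibitem{Y} L.-S.~Young, \emph{Entropy of continuous flows on compact $2$-manifolds}, Topology 16 (1977), 469--471.

\end{thebibliography}

\end{document}
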